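# Wigner–Dyson and Poisson level statistics in the Quantum Random Energy Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local eigenvalue statistics of the Quantum Random Energy Model (QREM) at extensive energies. For every transversal field $\Gamma\ge2$ there is an explicit energy density $\varepsilon_c$ at which they change. At Lebesgue-most energies, the unfolded spectrum converges to the bulk process of the Gaussian Orthogonal Ensemble (GOE) for densities $1/\Gamma\le\varepsilon<\varepsilon_c$, and to a Poisson process for $\varepsilon_c<\varepsilon<\sqrt{2\ln2}$. The threshold is the mobility edge predicted by Faoro, Feigel'man and Ioffe. The proof shows that rare chains of deep configurations act like independent off-diagonal matrix elements, although all the disorder is diagonal.

## 1 Introduction

Level statistics are the standard test for many-body localization. Neighbouring levels should be independent in a localized phase, and should repel like random matrix eigenvalues in an extended phase. The QREM is the simplest spin glass for which such a transition has been predicted as a function of the energy density [LPS14, BLPS16].

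Manai and Warzel established the free energy of the QREM [MW20] and described its extreme eigenvalues and eigenvectors [MW23]. In their work on the dynamical phase diagram of the REM [MW25], they control eigenfunctions at energies above the norm of the transversal field, the conjectured localization regime. Here we study energies below that norm, and prove the transition in the level statistics for $\Gamma\geq2$.

### 1.1 The model

Let $\mathcal Q_N=\{-1,1\}^N$, with Hamming distance $d$ and adjacency matrix $T$. The QREM is
$$H=\Gamma T+U\quad\text{on }\ell^2(\mathcal Q_N),$$
where the $U(x)$ are independent centred Gaussians of variance $N$. We put $\beta_c=\sqrt{2\ln2}$ and
$$\phi(t)=\tfrac{1+t}2\ln(1+t)+\tfrac{1-t}2\ln(1-t),\qquad s(t)=\ln2-\phi(t).$$
A Hamming sphere of radius $N(1-t)/2$ has $e^{Ns(t)+o(N)}$ points.

### 1.2 Local level statistics

Near an energy $E$ we unfold the eigenvalues $E_j$ of $H$ by setting
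$$\Xi_N(E)=\sum_j\delta_{\varrho_N(E)(E_j-E)},\qquad \varrho_N(E)=\frac{2^N}{\sqrt{2\pi N}}\exp\Big(\Gamma^2-\frac{E^2}{2N}\Big).$$
The two candidate limits are the Poisson process and the bulk limit $\mathrm{Sine}_1$ of the GOE, both of unit intensity.

### 1.3 The transition

Let $\varepsilon_c=\varepsilon_c(\Gamma)$ be the unique positive solution of
$$\varepsilon^2=s(\varepsilon/\Gamma).$$

**Theorem 1.1.** *Let $\Gamma\ge2$ and $1/\Gamma\le\varepsilon<\beta_c$ with $\varepsilon\neq\varepsilon_c$. For every bounded, vaguely continuous function $\Psi$ of a point configuration,*
$$\int_0^1\Psi\big(\Xi_N(\varepsilon N+x)\big)\,dx\ \longrightarrow\ \begin{cases}\mathbb E\,\Psi(\mathrm{Sine}_1),&\varepsilon<\varepsilon_c,\\ \mathbb E\,\Psi(\mathrm{Poisson}),&\varepsilon>\varepsilon_c,\end{cases}$$
*in probability as $N\to\infty$.*

We add some comments.

1. Negative energies follow by symmetry. One has $\varepsilon_c(2)\approx0.784$ and $\varepsilon_c\uparrow\sqrt{\ln2}$ as $\Gamma\to\infty$. In this limit the interval $[1/\Gamma,\varepsilon_c)$ exhausts the predicted extended phase.

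2. The threshold was derived heuristically in [FFI19], by a mapping to the Rosenzweig–Porter model. A related impurity band model is analysed in [S+20]. The threshold differs from the value $\varepsilon\approx\Gamma$ proposed for small fields in [LPS14].

3. The GOE statement is the main point, and we know of no earlier proof of it. With diagonal disorder, GOE statistics are known for long thin boxes [VV14], for tori with disorder vanishing in the volume [YY26], and for random regular graphs, where the graph supplies further randomness [OAI26]. The all-to-all analogue of the QREM is treated in [ASW15].

4. We do not treat $\Gamma<2$, $\varepsilon<1/\Gamma$ or $\varepsilon=\varepsilon_c$. Nor do we treat the narrow bands into which the eigenvalues of $\Gamma T$ split. They contain many levels but have vanishing Lebesgue measure.

As in [MW23, MW25], we first reduce $H$ to the deep configurations. We then follow the strategy of comparison with Dyson Brownian motion [ESY11]. The new step is the comparison itself. We join two independent resonant configurations by a chain of slightly detuned ones. This hardly changes the law of the potential, yet it changes one off-diagonal entry of the effective Hamiltonian by a prescribed amount. Edge switchings play a similar role for random regular graphs [BHKY17].

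## 2 Proof of the main result

### 2.1 The effective Hamiltonian

Fix $\Gamma,\varepsilon$ as in the theorem and put $t=\varepsilon/\Gamma$. We write $a\lesssim b$ if $a\le e^{o(N)}b$, and $a\approx b$ if also $b\lesssim a$. An event is *likely* if its probability is at least $1-e^{-cN}$ for some $c>0$. It is *overwhelming* if this holds for every $c$.

Our assumptions imply
$$\ln(1+t)<\varepsilon^2,\qquad s(\sqrt{1-t^2})+\phi(t)<\varepsilon^2/2. \tag{2.1}$$
The first inequality follows from $t\le\varepsilon^2$. For the second, use $\Gamma^{-2}\le t<0.59$. Then $r=(1-\sqrt{1-t^2})/2\le0.28t^2$, so $s(\sqrt{1-t^2})\le r\ln(e/r)\le0.28t^2(2.28+4\ln\Gamma)$. Also $\phi(t)\le0.55t^2$, and the sum is below $\Gamma^2t^2/2$.

Fix $q_*<\sqrt{1-t^2}$ with $s(q_*)+\phi(t)<\varepsilon^2/2$, and put $r_*=\lfloor N(1-q_*)/2\rfloor$.

Let $P_l$ be the projection onto the eigenvalue $N-2l$ of $T$, and let $\lambda_l=\Gamma(N-2l)+1/\varepsilon$. Fix a small $a_0>0$ and take $k$ with $|\lambda_k-\varepsilon N|\le3\Gamma$. The energy $E$ will be uniform on $J=[\lambda_k+a_0,\lambda_k+2\Gamma-a_0]$, independently of $U$. The relevant scales are
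$$p=e^{-N\varepsilon^2/2},\quad M=\frac{2^Np}{\sqrt{2\pi N}},\quad \eta=\frac1M,\quad K=\binom Nk,\quad w=\frac{pK}{2^N}.$$
Here $\eta$ is the order of the level spacing and $w$ is the golden-rule width of a level. Their ratio is
$$Mw\approx e^{\kappa N},\qquad\kappa=s(t)-\varepsilon^2,$$
and $\kappa>0$ exactly when $\varepsilon<\varepsilon_c$. If $\mathfrak v$ is the volume of a ball of radius $r_*$, then
$$p\,\mathfrak v\ \text{ and }\ M\mathfrak v/K\ \text{ are exponentially small.}\tag{2.2}$$

Put $\delta=N^{-1/10}$ and $\mathcal L=\{x:|U(x)|>(\varepsilon-\delta)N\}$. Let $U^0$ agree with $U$ off $\mathcal L$. On $\mathcal L$, let it consist of independent copies of $U(x)$ conditioned on $|U(x)|\le(\varepsilon-\delta)N$. Then $U^0$ is i.i.d. and independent of $(\mathcal L,U|_{\mathcal L})$.

Write $H^0=\Gamma T+U^0$ and $\Delta=U-U^0$. The resolvents of $H$ and $H^0$ are $G(\zeta)$ and $G^0(\zeta)$, and $G^0=G^0(E)$. By Lemma 3.1 below, $J$ lies in a spectral gap of $H^0$. In this gap the eigenvalues of $H$ are the points where
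$$\mathcal A(\zeta)=\Delta^{-1}+G^0(\zeta)\quad\text{on }\ell^2(\mathcal L)$$
is singular. With $D_x=\|G^0\delta_x\|^2\approx1$ we define
$$h=-D^{-1/2}\mathcal A(E)D^{-1/2}=\operatorname{diag}(u)+V,\qquad V(x,y)=-\frac{G^0(x,y)}{\sqrt{D_xD_y}}\quad(x\ne y).$$
We set $u_x=\infty$ for $x\notin\mathcal L$, and let $V_z$ be the restriction of $V(z,\cdot)$ to $\mathcal L\setminus\{z\}$.

We call $(U^0,E)$ the *environment*. It determines the kernel $V$ on all of $\mathcal Q_N$. Statements about $h$ are made conditionally on the environment. They hold for *most* environments, meaning outside an event of probability $o(1)$. This event may depend on the finitely many small parameters used below.

For a Hermitian matrix $A$ we use the norm
$$\|b\|_A^2=\langle b,(1+|A-i\eta|^{-1})b\rangle\ \asymp\ \|b\|^2+\int_\eta^1\|(A-i\nu)^{-1}b\|^2\,d\nu.\tag{2.3}$$
Put $Z_x=\|\delta_x\|_h^2$ for $x\in\mathcal L$, put $Z_x=0$ otherwise, and let $Z=\sum_xZ_x$.

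### 2.2 Three key estimates

The following propositions are proved in Section 3.

**Proposition 2.1.** *For most environments:*

*(a) The $u_x$ are independent, and $\mathbb P(x\in\mathcal L)\lesssim p$. On $\mathbb R$ they have densities $\rho_x\lesssim p$, with $\rho_x(0)\approx p$ and $\rho_x(u)=\rho_x(0)(1+O(N^C|u|))$ for $|u|\le N^{-C}$. Moreover, $\varkappa:=\eta\sum_x\rho_x(0)=\varrho_N(E)/M+o(1)$.*

*(b) For $\theta>0$ and uniformly random $z$, it is likely that $\|V_z\|_h^2\le e^{\theta N}w$.*

*(c) For $f\in C_c^\infty(\mathbb R)$, $\operatorname{Tr}f(M(H-E))-\operatorname{Tr}f(Mh)\to0$ in probability.*

Note that $\varkappa$ is bounded above and below. Let $h^{(x)}$ be $h$ with the site $x$ removed. It has the law of $h$ conditioned on $x\notin\mathcal L$, so (b) also applies to $\|V_x\|_{h^{(x)}}$.

**Proposition 2.2.** *Let $\kappa>0$ and $\theta>0$. For most environments,*
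$$\mathbb E\sum_xZ_x\,1[Z_x>e^{\theta N}/w]\le Me^{-cN}.$$

For the third estimate, fix a test function
$$F(A)=F_0\big(\operatorname{Tr}f_1(MA),\dots,\operatorname{Tr}f_j(MA)\big),$$
where $f_i\in C_c^\infty$ and $F_0$ is bounded with all its derivatives. For small $\theta,\sigma>0$ put
$$R=we^{\theta N},\quad v=we^{-2\theta N},\quad\tau=e^{\sigma N},\quad\mathcal S=\{x:|u_x|\le R\},\quad X=\sum_x\mathbb E\frac{1[|u_x|>R]}{u_x}.$$
Then $|X|\lesssim M$. Let $W$ be an independent GOE matrix on $\mathcal Q_N$, with variances $1+\delta_{xy}$. Restricting it to $\mathcal L$, we define
$$h_a=h+\eta\sqrt a\,W+a\eta^2X,\qquad0\le a\le\tau.$$
Finally, let $\mathsf e_{xy}=|x\rangle\langle y|+|y\rangle\langle x|$.

**Proposition 2.3.** *Let $\kappa>0$. There are $c_0>0$ and a symmetric random variable $\xi$ with $0<|\xi|\le1$, whose law does not depend on $N$, with the following property. For all small enough $\theta,\sigma$, most environments, and all $a\in[0,\tau]$,*
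$$\Big|\sum_{x\ne y}\mathbb E\,1[x,y\in\mathcal S]\,\big(F(h_a+\xi v\,\mathsf e_{xy})-F(h_a)\big)\Big|\le(MR)^2e^{-c_0N},$$
*where $\xi$ is independent of $h_a$.*

### 2.3 Counting eigenvalues

Let $\mathcal G(\zeta)=(h-\zeta)^{-1}$, let $\mu_x$ be the spectral measure of $h$ at $x$, and let $\mathsf N(I)=\sum_x\mu_x(I)$ be the number of eigenvalues in $I$. We have
$$\mathcal G_{xx}(\zeta)=\frac1{u_x-g_x(\zeta)},\qquad g_x(\zeta)=\zeta+\langle V_x,(h^{(x)}-\zeta)^{-1}V_x\rangle,$$
and $g_x$ does not depend on $u_x$. This gives the spectral averaging identities $\int\operatorname{Im}\mathcal G_{xx}\,du_x=\pi$ and $\int\mu_x(I)\,du_x=|I|$. For $\operatorname{Im}g\ge\eta$ and $\eta\le R'\le1$, direct integration gives
$$\int_{|u|>R'}\operatorname{Im}\frac{du}{u-g}\le C\min\Big\{1,\frac{|g|}{R'}\Big\},\qquad\int_{|u|>R'}\Big|\frac1{u-g}-\frac1u\Big|\rho_x(u)\,du\lesssim p\min\Big\{1,\frac{|g|}{R'}\Big\}.\tag{2.4}$$

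**Lemma 2.4.** *(i) The average of $Z_x$ over $u_x$ is $\lesssim p$, and $\mathbb EZ^j\lesssim M^j$ for every $j$.*

*(ii) If $I\subset[-w,w]$ is an interval with $|I|\ge\eta$ and $\operatorname{dist}(0,I)\le w^{-1/8}|I|$, then*
$$\mathbb E\mathsf N(I)=\varkappa M|I|(1+O(e^{-cN})),\qquad\operatorname{Var}\mathsf N(I)\le\mathbb E\mathsf N(I)+O(e^{-cN})(M|I|)^2.$$

*Proof.* We use the argument of [CGK09]. The first claim in (i) is spectral averaging in (2.3). Let $\mathsf N^{(x)}$ count eigenvalues of $h^{(x)}$. Interlacing gives $|\mathsf N-\mathsf N^{(x)}|\le1$, so $\mathsf N^j\le\sum_x\mu_x(I)(\mathsf N^{(x)}+1)^{j-1}$. Averaging over $u_x$ and iterating yields $\mathbb E\mathsf N(I)^j\lesssim(1+M|I|)^j$. A dyadic decomposition of the spectrum gives the bound on $Z$.

For (ii), let $\zeta$ be the centre of $I$ plus $i|I|$. Then $\mu_x(I)\le2|I|\operatorname{Im}\mathcal G_{xx}(\zeta)$. By Proposition 2.1(b), $|g_x(\zeta)|\le w^{3/4}$ is likely for uniform $x$. Applying (2.4) with $R'=\sqrt w$, the average of $\mu_x(I)$ over $u_x$ is $\rho_x(0)|I|(1+O(e^{-cN}))$, up to an error $\lesssim p|I|\min\{1,|g_x|/\sqrt w\}$. This gives the mean.

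For the variance, insert the same estimate into $\mathsf N(\mathsf N-1)\le\sum_x\mu_x(I)\mathsf N^{(x)}$. Use $\mathbb E\mathsf N^{(x)}\le\mathbb E\mathsf N/\mathbb P(x\notin\mathcal L)$ for the main term and Cauchy–Schwarz for the error. ∎

In particular, $Z\le\tau M$ is overwhelming. Let $\mathsf D=|h-i\tau^3\eta|^{-1/2}$. Chevet's inequality gives $\mathbb E_W\|\mathsf DW\mathsf D\|\le C\|\mathsf D\|\|\mathsf D\|_{\rm HS}$. Together with Gaussian concentration, this shows that $\|\mathsf D(h_a-h)\mathsf D\|\le1/2$ is overwhelming. By Lemma A.1, so is the bound
$$\|b\|_{h_a}^2\lesssim\tau^3\|b\|_h^2\quad\text{for all }b.\tag{2.5}$$
All quantities below are bounded by $e^{CN}$, so we ignore the complements of overwhelming events.

### 2.4 Comparison with Dyson Brownian motion

**Lemma 2.5.** *If $\kappa>0$ and $\theta,\sigma$ are suitably small, then $\mathbb EF(h_\tau)-\mathbb EF(h)\to0$.*

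*Proof.* Fix $\theta<\min\{c_0/10,\kappa/2\}$ small enough for Proposition 2.3. The constants $c$ below depend on $\theta$ but not on $\sigma$. Let $\partial_{xy}$ and $\partial_1$ be the derivatives in the directions $\mathsf e_{xy}$ and the identity. Then
$$\frac d{da}\mathbb EF(h_a)=\eta^2\,\mathbb E\Big[\frac14\sum_{x,y\in\mathcal L}\partial_{xy}^2F+X\partial_1F\Big](h_a).\tag{2.6}$$
By the Helffer–Sjöstrand formula, $\operatorname{Tr}f(MA)$ is an integral of $\eta\operatorname{Tr}(A-\eta z)^{-1}$ against a compactly supported measure in $z$. This measure integrates all powers of $|\operatorname{Im}z|^{-1}$, so such factors are harmless. In particular,
$$|\partial_{xy}^jF(A)|\le C_j(\|\delta_x\|_A\|\delta_y\|_A)^j.$$

*Distinct $x,y\in\mathcal S$.* Put $\alpha=v\|\delta_x\|_{h_a}\|\delta_y\|_{h_a}$, so that $\alpha^2\lesssim\tau^6v^2Z_xZ_y$. Since $\xi$ is symmetric,
$$\Big|\mathbb E_\xi F(h_a+\xi v\mathsf e_{xy})-F(h_a)-\tfrac12v^2\,\mathbb E\xi^2\,\partial_{xy}^2F(h_a)\Big|\lesssim\min\{\alpha^2,\alpha^4\}.$$
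For $\alpha\le1/4$ this is Taylor's formula and Lemma A.1. Otherwise it follows from the boundedness of $F$.

If $Z_x,Z_y\le e^{\theta N}/w$, then $\alpha^4\lesssim\tau^6e^{-2\theta N}\alpha^2$. For the other pairs we use the bound $\alpha^2$ and Proposition 2.2. Proposition 2.3 now gives
$$\Big|\mathbb E\sum_{x\ne y\in\mathcal S}\partial_{xy}^2F(h_a)\Big|\lesssim M^2\big(e^{(6\theta-c_0)N}+\tau^Ce^{-cN}\big).$$

*The terms $x=y\in\mathcal S$.* By Proposition 2.2 they contribute at most $\tau^C\,\mathbb E\sum_xZ_x^2\lesssim\tau^CM^2e^{-cN}$.

*Pairs outside $\mathcal S\times\mathcal S$.* Let $\mathcal G$ now be the resolvent of $h_a$. We have $\partial_1\operatorname{Tr}\mathcal G=-\operatorname{Tr}\mathcal G^2$, $\partial_{xy}\operatorname{Tr}\mathcal G=-2(\mathcal G^2)_{xy}$, and
$$\tfrac14\partial_{xy}^2\operatorname{Tr}\mathcal G=(\mathcal G^2)_{xy}\mathcal G_{xy}+\tfrac12\big((\mathcal G^2)_{xx}\mathcal G_{yy}+(\mathcal G^2)_{yy}\mathcal G_{xx}\big).$$
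Summed over these pairs and combined with the $X$ term, the last bracket gives
$$\operatorname{Tr}\mathcal G^2\,(\operatorname{Tr}_{\mathcal S^c}\mathcal G-X)+\operatorname{Tr}_{\mathcal S^c}\mathcal G^2\,\operatorname{Tr}_{\mathcal S}\mathcal G.$$
The off-diagonal terms are bounded by Cauchy–Schwarz and Ward's identity. The resolvent identity moves the spectral parameter to $i\eta$. The total contribution to the bracket in (2.6) is therefore
$$\lesssim\tau^CM\Big(\sum_{x\notin\mathcal S}\Big|\mathcal G_{xx}(i\eta)-\frac1{u_x}\Big|+\Big|\sum_{x\notin\mathcal S}\frac1{u_x}-X\Big|\Big).$$

The last sum has mean $X$ and variance $\lesssim M/R\le M^2e^{-cN}$. For the first sum, write $\mathcal G_{xx}=1/(u_x-g)$. Here $g$ is formed from the minor of $h_a$ and the row $V_x+\eta\sqrt aW_x$. By (2.5) and Proposition 2.1(b), $|g|\le Re^{-\theta N/2}$ is likely for uniform $x$ when $\sigma$ is small. By (2.4), the first sum has mean $\lesssim Me^{-cN}$.

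Thus (2.6) is $\lesssim\tau^Ce^{-cN}$. Integrate over $a\le\tau$ and take $\sigma$ small. ∎

We next use the following theorem of Landon, Sosoe and Yau [LSY19, Thm. 2.2]. Let $\mathsf V$ be a deterministic real diagonal $n\times n$ matrix of polynomially bounded norm, with normalized Stieltjes transform $m$. Suppose that
$$c\le\operatorname{Im}m(x+iy)\le C\quad\text{for }|x|\le\mathsf G,\ \mathsf g\le y\le10.$$
Suppose also that, for some $c'>0$, one has $n^{c'-1}\le\mathsf g\le n^{-c'}$, $\mathsf G\le n^{-c'}$ and $\mathsf gn^{c'}\le\mathsf t\le n^{-c'}\mathsf G^2$. Then at any $|x|\le\mathsf G/2$, the correlation functions of $\mathsf V+\sqrt{\mathsf t/n}\,W$, unfolded by the density of the free convolution, converge to those of $\mathrm{Sine}_1$.

**Lemma 2.6.** *If $\kappa>0$ and $\sigma$ is small, the spectrum of $\varkappa Mh_\tau$ converges in law to $\mathrm{Sine}_1$.*

*Proof.* Let $\Lambda$ be the diagonal matrix of eigenvalues of $Mh$. We must study $\Lambda+\sqrt\tau W+\tau\eta X$.

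Partition $[-\tau^{1.85},\tau^{1.85}]$ into intervals of length about $\tau^{0.94}$. Add the dyadic intervals on both sides, up to $\tau^{2.5}$. By Lemma 2.4 and Chebyshev's inequality, with probability $1-o(1)$ each of them contains $\varkappa+o(1)$ eigenvalues per unit length. With the same probability, $\operatorname{Tr}|\Lambda-i|^{-1}\lesssim1$. We condition on such a $\Lambda$.

Split $\Lambda$ into the inner block $\Lambda_{\rm i}$, where $|\Lambda_j|\le\tau^{2.5}$, and the outer block $\Lambda_{\rm o}$. Let $n\asymp\tau^{2.5}$ be the size of the inner block.

*The outer block.* For bounded $\mu$ put $\mathcal R(\mu)=(\Lambda_{\rm o}+\sqrt\tau W_{\rm oo}+\tau\eta X-\mu)^{-1}$. By Chevet's inequality, with probability $1-o(1)$ it has the form $|\Lambda_{\rm o}|^{-1/2}O(1)|\Lambda_{\rm o}|^{-1/2}$. Hence $|\operatorname{Tr}\mathcal R|\lesssim1$ and $\|\mathcal R\|_{\rm HS}^2\lesssim\tau^{-2.5}$.

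The Schur complement onto the inner block is $A-\mu-\Delta_1-\Delta_2(\mu)$, where
$$A=\Lambda_{\rm i}+\sqrt\tau W_{\rm ii}+\tau(\eta X-\operatorname{Tr}\mathcal R(0)),\qquad\Delta_1=\tau\big(W_{\rm io}\mathcal R(0)W_{\rm oi}-\operatorname{Tr}\mathcal R(0)\big),$$
and $\pm\Delta_2(\mu)\le C\tau W_{\rm io}\mathcal R(0)^2W_{\rm oi}$. The scalar shift in $A$ is $\lesssim\tau$ and independent of $W_{\rm ii}$.

*The inner block.* The quoted theorem applies with $\mathsf V=\Lambda_{\rm i}/n$, $\mathsf g=\tau^{0.95}/n$, $\mathsf t=\tau/n$ and $\mathsf G=\tau^{1.8}/n$. To identify the density of the free convolution at $x$, let $\omega$ be its subordination point. Then $|\omega-x|\le\sqrt{\mathsf t}$ and $\mathsf t\operatorname{Im}m(\omega)\le\operatorname{Im}\omega$, which forces $\operatorname{Im}\omega\ge\mathsf g$. The density is therefore $\operatorname{Im}m(\omega)/\pi=\varkappa+o(1)$. So the spectrum of $\varkappa A$ converges to $\mathrm{Sine}_1$.

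*The error terms.* The same theorem bounds the expected number of eigenvalues of $A$ in unit intervals, up to distance $\tau^{1.8}/4$. Beyond that distance we use Weyl's inequality and $\|\sqrt\tau W_{\rm ii}\|\le C\tau^{1.75}$. Thus $\operatorname{Tr}|A-i|^{-1}\lesssim1$ with probability $1-o(1)$.

Since $W_{\rm io}$ is independent of $A$ and $\mathcal R$, averaging over it gives
$$\mathbb E\big\||A-i|^{-1/2}\Delta_1|A-i|^{-1/2}\big\|_{\rm HS}\le C\tau\|\mathcal R\|_{\rm HS}\operatorname{Tr}|A-i|^{-1}\lesssim\tau^{-1/4}.$$
The trace bounds the corresponding norm of $\Delta_2$ by $\lesssim\tau^{-3/2}$. Lemma A.2, with $\eta=M=1$, completes the proof. ∎

### 2.5 Proof of Theorem 1.1

If $\kappa>0$, Lemmas 2.5 and 2.6 show that the spectrum of $\varkappa Mh$ converges to $\mathrm{Sine}_1$.

Let $\kappa<0$, so that $w/\eta$ is exponentially small, and fix $z$ in the upper half plane. For uniform $x$, Proposition 2.1(b) makes $|g_x(\eta z)-\eta z|\le\eta e^{-cN}$ likely. Integration over $u_x$ gives
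$$\mathbb E\Big|\eta\operatorname{Im}\operatorname{Tr}\mathcal G(\eta z)-\sum_x\operatorname{Im}\frac1{Mu_x-z}\Big|\to0.$$
So the spectrum of $Mh$ has the same vague limits as the independent points $Mu_x$. After multiplication by $\varkappa$, these converge to a Poisson process.

In both cases Proposition 2.1(a),(c) transfers the limit to $\Xi_N(E)$. Two intervals $J$ cover $[\varepsilon N,\varepsilon N+1]$ up to measure $2a_0$, and $a_0$ is arbitrary. This proves convergence in law when $U$ and $E\in[\varepsilon N,\varepsilon N+1]$ are both random.

Finally, consider the law of $\Xi_N(E)$ over $E$ at fixed $U$. Each of its subsequential limits is a random translation invariant law whose mean is the limit just found. The Poisson and $\mathrm{Sine}_1$ processes are ergodic, hence extremal among such laws. The limit is therefore deterministic. ∎

## 3 Properties of the QREM

### 3.1 Spectral gaps of the background

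We shall use that $T$, restricted to a ball of radius $r$, has norm at most $2\sqrt{rN}$.

Let $|\lambda-\varepsilon N|\le9\Gamma$, and let $H_B$ be the restriction of $H^0$ to the ball $B$ of radius $\sqrt N$ about $z$. Then $\|H_B\|\le\lambda-\delta N/2$. By the Neumann series, $g=(\lambda-H_B)^{-1}\delta_z$ has norm at most $e^{-c\delta\sqrt N}$ on the boundary of $B$. Hence
$$(\lambda-H^0)g=\delta_z+O(N^{-\infty}),\tag{3.1}$$
where $O(N^{-\infty})$ means smaller than every power of $1/N$.

**Lemma 3.1.** *With probability $1-o(1)$, the spectrum of $H^0$ in $[\varepsilon N-8\Gamma,\varepsilon N+8\Gamma]$ lies within $O(N^{-0.9})$ of the points $\lambda_l$. The spectral projection $\widetilde P$ for the part near $\lambda_k$ satisfies $\|\widetilde P-P_k\|_{\rm HS}^2\le CKN^{-0.8}$.*

*Proof.* Write $U$ for $U^0$. Let $P=1[\Gamma T>\delta N/2]$ and $Q=1-P$. Then $P(z,z)\le e^{-c\delta^2N}$, so $\|P1_B\|=O(N^{-\infty})$. Put $\mathcal R=Q(\lambda-QH^0Q)^{-1}Q$, which satisfies $0\le\mathcal R\le3/(\delta N)$. The Schur complement of $H^0-\lambda$ on the range of $P$ is
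$$\Gamma T+\mathcal F-\lambda,\qquad\mathcal F=P(U+U\mathcal RU)P.$$

We have $\partial\mathcal F/\partial U(z)=b_zb_z^*$ with $b_z=P(1+U\mathcal R)\delta_z$. By (3.1), $\mathcal R\delta_z=g+O(N^{-\infty})$, so $\|b_z\|=O(N^{-\infty})$. Also $\|\sum_zb_zb_z^*\|\le C\delta^{-2}$.

Each $U(z)$ is a $\sqrt N$-Lipschitz function of a standard Gaussian. The Maurey–Pisier inequality [Pis86] and the norm bound for matrix Gaussian series [Tro15] give
$$\mathbb E\|\mathcal F-\mathbb E\mathcal F\|\le CN\,\mathbb E\Big\|\sum_z(b_zb_z^*)^2\Big\|^{1/2}=O(N^{-\infty}).$$
A polynomial grid makes this uniform in $\lambda$.

To compute the mean, put $\mathcal R_0=Q(\lambda-\Gamma T)^{-1}$ and expand
$$\mathcal R=\mathcal R_0+\mathcal R_0U\mathcal R_0+\mathcal R_0U\mathcal RU\mathcal R_0.$$
The first term contributes $\mathbb EU(z)^2\,\mathcal R_0(z,z)=1/\varepsilon+O(1/N)$. The second contributes zero by symmetry. The third is nonnegative and at most $\frac3{\delta N}\mathbb E[U\mathcal R_0U^2\mathcal R_0U]$. This last expectation is diagonal and bounded.

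Hence $\|\mathcal F-P/\varepsilon\|=O(N^{-0.9})$. This locates the spectrum, and counting positive eigenvalues of the Schur complement shows that $\widetilde P$ has rank $K$.

For a normalized eigenvector $\psi$ in the range of $\widetilde P$, we obtain $\|(P-P_k)\psi\|=O(N^{-0.9})$ and $Q\psi=\mathcal RUP\psi$. With probability $1-o(1)$, $\|UP_k\|_{\rm HS}^2\le2NK$. Summing over $\psi$ gives $\|(1-P_k)\widetilde P\|_{\rm HS}^2\le CKN^{-0.8}$. Since the ranks agree, the claim follows. ∎

Thus $G^0(\zeta)$ is analytic and bounded on a fixed neighbourhood of the closed annulus
$$\mathbb A=\{a_0/2\le|\zeta-\lambda_k|\le2\Gamma-a_0/2\}.$$

### 3.2 Tunneling amplitudes

**Lemma 3.2.** *With probability $1-o(1)$,*
$$\sum_{d(x,y)>r_*}\ \sup_{\zeta\in\mathbb A}|G^0(x,y;\zeta)|^2\lesssim K.$$

*Proof.* By [MW20], $N^{-1}\ln(2^{-N}\operatorname{Tr}e^{\beta H})$ converges to $\max\{\ln\cosh\beta\Gamma,\,p_{\rm REM}(\beta)\}$. Here $p_{\rm REM}(\beta)$ is $\beta^2/2$ for $\beta\le\beta_c$ and $\beta\beta_c-\ln2$ otherwise. For $\Gamma\ge2$ the first entry is the larger one.

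The variable $U^0(x)$ is smaller than $U(x)$ in convex order, and $\ln\operatorname{Tr}e^{\beta H}$ is convex in the potential. With Gaussian concentration and symmetry, we get $\operatorname{Tr}e^{\pm\beta H^0}\lesssim(2\cosh\beta\Gamma)^N$ for each $\beta$. Chernoff's bound then gives
$$\|H^0\|\le\Gamma N+o(N),\qquad\operatorname{Tr}e^{N\phi(H^0/\Gamma N)}\lesssim2^N,$$
where $\phi=\ln2$ outside $[-1,1]$.

Let $\mathsf p$ be the polynomial of Lemma A.3. The polynomial $(1-\mathsf p(\lambda))/(\lambda-\zeta)$ has degree less than $r_*$. So $G^0(\zeta)$ and $G^0(\zeta)\mathsf p(H^0)$ have the same entries at distances above $r_*$. At fixed $\zeta$, the sum is therefore at most $C\operatorname{Tr}|\mathsf p(H^0)|^2\lesssim K$. The mean value inequality on a slightly larger annulus yields the supremum. ∎

Our lower bounds will first hold only on sets that are not too small. The next lemma spreads them to nearby points. We combine it with the concentration inequality for product measures with $N$ coordinates:
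$$\mu(A)\ge e^{-\gamma^2N/2}\quad\Longrightarrow\quad\mu(d(\cdot,A)>\gamma N)\le e^{-\gamma^2N/2}.\tag{3.2}$$

**Lemma 3.3.** *For small $\theta>0$ there are $\gamma,c>0$ with the following property. Let $H^\sharp\in\{H^0,H\}$, $\nu\in[0,w]$, $G^\sharp=(H^\sharp-E-i\nu)^{-1}$ and $x\in\mathcal Q_N$. Let $A_z$ be deterministic matrices. With probability at least $1-e^{-cN}$ in the potential and $E$,*
$$\|A_zG^\sharp\delta_x\|\ge e^{-\theta N}\|A_zG^\sharp\delta_z\|\quad\text{whenever }d(x,z)\le\gamma N.$$

*Proof.* Let $m=\lfloor\gamma_0N\rfloor$ with $\gamma_0$ a small constant. It is likely that the potential is bounded by $\varepsilon N/2$ on the ball of radius $2m$ about $x$. On this ball $H^\sharp+\varepsilon N/2$ then has nonnegative entries and norm at most $5\varepsilon N/4$. With $\zeta=E+i\nu$ and $\Pi=(H^\sharp+\varepsilon N/2)/(\zeta+\varepsilon N/2)$,
$$-G^\sharp=(\zeta+\varepsilon N/2)^{-1}\sum_{j<2m}\Pi^j-\Pi^mG^\sharp\Pi^m.$$

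Let $r=d(x,z)\le\gamma N$. For $\nu=0$, the $r!$ geodesics show that the first term has $(x,z)$ entry at least $r!\,(c/N)^{r+1}$. Switching on $\nu$ changes it by $O(w)$. The $(x,z)$ entry of the last term is $O((5/6)^m)$ outside a set of $E$ of measure $O((5/6)^m)$, by the weak-$L^1$ bound for Stieltjes transforms. The same applies to the $(z,z)$ entry. For small $\gamma$ it is thus likely that, for all these $z$,
$$|G^\sharp(x,z)|\ge e^{-\theta N/2},\qquad|G^\sharp(z,z)|\ge c/N.$$

Fix $z\ne x$. The variable $Y=1/G^\sharp(z,z)$ is the potential at $z$ minus a number independent of it. By the rank-one formula, there are a vector $b$ and a unit vector $b'$, also independent of that potential, such that
$$\frac{\|A_zG^\sharp\delta_x\|}{|G^\sharp(x,z)|\,\|A_zG^\sharp\delta_z\|}=\|Y^2b+Yb'\|\ge|Y|\,|1+\langle b',b\rangle Y|.$$
The probability that $|Y|\le CN$ and the right side is below $e^{-\theta N/2}$ is at most $CNe^{-\theta N/4}$. A union bound over $z$ finishes the proof for small $\gamma$. ∎

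A pair $(x,y)$ is *$q$-correlated* if the coordinate pairs $(x_i,y_i)$ are i.i.d., with uniform marginals and $\mathbb Ex_iy_i=q$. Put
$$\ell(q)=we^{N(\phi(q)-\kappa)/2}\approx\big(K2^{-N}e^{-Ns(q)}\big)^{1/2}.$$
We also need a kernel of modulus one that oscillates like $P_k$. Let
$$\Phi(x,y)=e^{i\alpha d(x,y)},\qquad\sin^2(\alpha/2)=k/N.$$
Its eigenvalue on the range of $P_l$ is $(1+e^{i\alpha})^{N-l}(1-e^{i\alpha})^l$. By Stirling's formula,
$$\|\Phi\|^2\approx2^N(1+t)^N,\qquad|(\Phi P_k)(z,z)|\asymp N^{-1/4}\sqrt K.\tag{3.3}$$

**Lemma 3.4.** *Let $\theta,\gamma>0$ and $0\le q<q_*$. For most environments the following are likely.*

*(i) For a $q$-correlated pair, $e^{-\theta N}\ell(q)\le|V(x,y)|\le e^{\theta N}\ell(q)$.*

*(ii) For uniform $y$, there is $z(y)$ within distance $\gamma N$ of $y$ with $|(\Phi G^0)(z(y),y)|\ge e^{-\theta N}\sqrt K$.*

*Proof.* The upper bound in (i) follows from Lemma 3.2, Markov's inequality and the concentration of $d(x,y)$.

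For the lower bounds we use a standard property of subharmonic functions. If $f$ is analytic on $\mathbb A$, $|f|\le b_1$ there, and $\max_{|\zeta-\lambda_k|=\Gamma}|f|\ge b_0$, then
$$\int_J\ln(b_1/|f(E)|)\,dE\le C\ln(2b_1/b_0).\tag{3.4}$$

(i) By Lemma A.3, a fixed fraction of the distances $r$ within $N^{0.9}$ of $N(1-q)/2$ satisfy $\sum_{d(x,y)=r}P_k(x,y)^2\ge cK/N$. By Lemma 3.1, one of them also satisfies $\sum_{d(x,y)=r}|(\widetilde P-P_k)(x,y)|^2\le CKN^{-1.7}$. So $|\widetilde P(x,y)|\gtrsim\ell(q)$ for all but a fraction $o(1)$ of the pairs at this distance.

Now $\widetilde P$ is a contour integral of $G^0(\zeta)$ over $|\zeta-\lambda_k|=\Gamma$. Moreover, $\sup_{\mathbb A}|G^0(x,y;\cdot)|\lesssim\ell(q)$ for all but a fraction $o(1)$ of these pairs. By (3.4), for most $E$ at least half of them satisfy $|G^0(x,y)|\gtrsim\ell(q)$.

These pairs have $q$-correlated probability $e^{-o(N)}$. By (3.2), a $q$-correlated pair is likely to be within any fixed distance $\gamma'N$ of one of them. Apply Lemma 3.3 to each endpoint in turn, with a union bound over the ball about the first.

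(ii) By Lemma 3.1, the mean square of $(\Phi(\widetilde P-P_k))(z,z)$ over $z$ is at most $CKN^{-0.8}$. So (3.3) gives $|(\Phi\widetilde P)(z,z)|\gtrsim\sqrt K$ for all but a fraction $o(1)$ of the $z$. By Lemma 3.2 and (2.2), $\sup_{\mathbb A}|(\Phi G^0(\cdot))(z,z)|\lesssim\sqrt K$ holds in the same sense. Apply (3.4), then (3.2), and then Lemma 3.3 with $A_z=\Phi(z,\cdot)$. ∎

### 3.3 Proof of Proposition 2.1

(a) We have $u_x=-(\Delta_x^{-1}+G^0(x,x))/D_x$. So $\rho_x$ is the Gaussian density of $U(x)$ times $\Delta_x^2D_x$, restricted to $x\in\mathcal L$.

Let $b$ be the indicator of the neighbours of $x$, and let $B$ be the ball about $x$ used in (3.1). By (3.1) and the Schur formula, $u_x=0$ corresponds to
$$U(x)=E-\Sigma_x+O(N^{-\infty}),\qquad\Sigma_x=\Gamma^2\langle b,(E-H_{B\setminus x})^{-1}b\rangle\in[0,2\Gamma^2/\delta].$$
At this point $\Delta_x^2D_x=1+\Gamma^2\|(E-H_{B\setminus x})^{-1}b\|^2+o(1)=1+o(1)$. This gives the stated bounds on $\rho_x$.

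If $|U^0|\le N^{2/3}$ on the neighbours of $x$, a second-order resolvent expansion gives $\Sigma_x=\Gamma^2/\varepsilon+o(1)$. With probability $1-o(1)$, the other sites form a fraction at most $e^{-N^{1/3}/3}$, which beats the factor $e^{C/\delta}$. Summing the Gaussian densities gives the formula for $\varkappa$.

(b) For $\eta\le\nu\le1$ we have $\|\mathcal A(E+i\nu)-\mathcal A(E)\|\le C\nu$ and $\operatorname{Im}\mathcal A(E+i\nu)\ge c\nu/N^2$. Also $G\Delta=G^0\mathcal A^{-1}$ on $\ell^2(\mathcal L)$. The resolvent identity therefore gives, for $b\in\ell^2(\mathcal L)$,
$$\|\mathcal G(i\nu)D^{-1/2}b\|\approx\|\mathcal A(E+i\nu)^{-1}b\|\approx\|G(E+i\nu)\Delta b\|.\tag{3.5}$$
For a fixed vector $b'$, $\int\|G(E+i\nu)b'\|^2dE=\pi\|b'\|^2/\nu$. If $b(\zeta)$ is analytic on $\mathbb A$, Cauchy's formula and (2.3) yield
$$\int_J\|D^{-1/2}b(E)\|_h^2\,dE\lesssim\sum_{y\in\mathcal L}(1+\Delta_y^2)\sup_{\mathbb A}|b(y;\cdot)|^2.$$
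This plays the role of the smooth-family argument in [MW25].

We apply it to three families of vectors on $\mathcal L$:

- $V_z^{\rm far}$ is the part of $V_z$ at distance above $r_*$ from $z$.
- $V'_x(y)=(G^0)^2(x,y)/\sqrt{D_xD_y}$ for $y\ne x$, and $V'_x(x)=0$.
- $b_{x,z}(y)=(\Phi G^0)(z,y)/\sqrt{D_y}$ for $y\ne x$, and $b_{x,z}(x)=0$.

Since $\mathcal L$ is independent of $U^0$, we obtain for most environments
$$\mathbb E\sum_z\|V_z^{\rm far}\|_h^2\lesssim2^Nw,\qquad\mathbb E\sum_{x\in\mathcal L}\|V_x'\|_h^2\lesssim Mp,\qquad\mathbb E\sum_{x\in\mathcal L}\sum_{d(z,x)\le\gamma N}\|b_{x,z}\|_h^2\lesssim M^2\mathfrak v_\gamma.\tag{3.6}$$
Here $\mathfrak v_\gamma$ is the volume of a ball of radius $\gamma N$, and the first bound uses Lemma 3.2.

Let $\mathcal N$ be the $r_*$-neighbourhood of $\mathcal L$. Then $V_z=V_z^{\rm far}$ off $\mathcal N$, and $\mathbb P(z\in\mathcal N)\lesssim p\mathfrak v$. Markov's inequality proves (b).

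(c) Let $V'$ be the matrix with rows $V'_x$. The family
$$S(\mu)=-D^{-1/2}\mathcal A(E+\mu)D^{-1/2}=h-\mu-\mu V'+O(N^2\mu^2)$$
is strictly decreasing, and is singular exactly at the eigenvalues of $H-E$, with multiplicity. By (3.6), for $|\mu|\le C\eta$ and with probability $1-o(1)$,
$$\big\||\mathcal G(i\eta)|^{1/2}(S(\mu)-h+\mu)|\mathcal G(i\eta)|^{1/2}\big\|\lesssim\eta\sqrt M\sqrt{Mp}+\eta.$$
This is exponentially small, so Lemmas A.2 and 2.4(i) apply. ∎

### 3.4 Proof of Proposition 2.2

Put $Y_z(\nu)=\operatorname{Im}g_z(i\nu)$. We show that, for uniform $x$, it is likely that
$$Y_x(\nu)\ge e^{-\theta N/2}w\quad\text{for all }\nu\in[\eta,w].\tag{3.7}$$
This suffices. Indeed, $\operatorname{Im}\mathcal G_{xx}(i\nu)\le1/Y_x(\nu)$ and $Y_x(\nu)\ge\nu$, so (3.7) implies $Z_x\le e^{\theta N}/w$. The event (3.7) does not involve $u_x$, and Lemma 2.4(i) bounds the contribution of its complement.

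Let $\vartheta>0$ be very small. We write $\lesssim_\vartheta$ for inequalities up to a factor $e^{C\vartheta N}$ with an absolute constant $C$. Fix $\nu\in[e^{\vartheta N}\eta,w]$.

*Step 1: many regular eigenvectors.* Use Lemma 3.4(ii) with the parameter $\vartheta$ and with $\mathfrak v_\gamma\le e^{\vartheta N}$. Let $\mathcal S'$ be the set of $x$ for which $z(x)$ exists and $|u_x|\le we^{2\vartheta N}$.

By Lemma 2.4, it is likely that $h$ has at least $\varkappa M\nu$ eigenvalues in $[-\nu,\nu]$. By spectral averaging, (2.4) and Proposition 2.1(b), it is likely that $\sum_{x\notin\mathcal S'}\mu_x([-\nu,\nu])\le M\nu e^{-cN}$.

The corresponding normalized eigenvectors $f$ satisfy $\sum_f|\langle b,f\rangle|^2\le2\nu\|b\|_h^2$ for every $b$. Put $\psi=G^0D^{-1/2}f$, so that $\|\psi\|\lesssim1$ and $|\psi(z)|\approx|\langle V_z,f\rangle|$ off $\mathcal L$. By (3.6), it is likely that at least half of these $f$ satisfy
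$$\|1_{\mathcal S'}f\|^2\ge\frac12,\qquad\sum_{x\in\mathcal S'}|\langle f,b_{x,z(x)}\rangle|^2\lesssim_\vartheta M,\qquad\sum_{z\notin\mathcal N}\psi(z)^2\lesssim_\vartheta\frac K{2^N}.\tag{3.8}$$

*Step 2: each of them is spread out.* For $x\in\mathcal S'$,
$$(\Phi\psi)(z(x))=(\Phi G^0)(z(x),x)D_x^{-1/2}f(x)+\langle f,b_{x,z(x)}\rangle.$$
Since $M/K$ is exponentially small, $\sum_{x\in\mathcal S'}|(\Phi\psi)(z(x))|^2\gtrsim_\vartheta K$.

Apply Lemma A.4 to the matrix with rows $\Phi(z(x),\cdot)$, whose squared norm is at most $\mathfrak v_\gamma\|\Phi\|^2$. The sites belong to $\mathcal S'$ independently, with probabilities $\lesssim_\vartheta pw$. By (3.3),
$$K\lesssim_\vartheta pw\|\Phi\|^2+\|\psi\|_1^2\approx Kp^2(1+t)^N+\|\psi\|_1^2.$$
By (2.1) the first term is negligible, so $\|\psi\|_1^2\gtrsim_\vartheta K$.

It is likely that $|\mathcal N|\lesssim_\vartheta M\mathfrak v$. By (2.2), the set $\mathcal N$ then contributes negligibly to $\|\psi\|_1$. Cauchy–Schwarz and the last bound in (3.8) now give
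$$|\psi(z)|\gtrsim_\vartheta\sqrt K\,2^{-N}\quad\text{on a fraction }\gtrsim_\vartheta1\text{ of the sites }z\notin\mathcal N.$$
Summing over the eigenvectors, we find a fraction $\gtrsim_\vartheta1$ of sites $z\notin\mathcal L$ with
$$Y_z(\nu)\ge\frac1{2\nu}\sum_f|\langle V_z,f\rangle|^2\gtrsim_\vartheta\frac{MK}{4^N}\approx w.$$

*Step 3: from this fraction to almost all sites.* It is likely that $\|U\|\le2N$. Then (3.5) and $G\delta_z=G^0(\zeta)\delta_z-G\Delta G^0(\zeta)\delta_z$ show that
$$Y_z(\nu)\approx\nu\|G(E+i\nu)\delta_z\|^2\quad\text{for }z\notin\mathcal L.$$
Take the radius from Lemma 3.3 for the parameter $\theta/8$, and then choose $\vartheta$ small enough for (3.2) at that radius. Lemma 3.3 with $A_z=1$ makes $Y_x(\nu)\gtrsim_\vartheta e^{-\theta N/4}w$ likely for uniform $x$.

A union bound covers all dyadic $\nu$. Since $Y_x(\nu)/\nu$ is decreasing, the remaining $\nu\in[\eta,w]$ cost at most a factor $2e^{\vartheta N}$. This proves (3.7). ∎

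### 3.5 Proof of Proposition 2.3

*Step 1: random chains.* Let $m$ be a large integer and $\beta=e^{-N/m^3}$. We draw a chain
$$\omega=(z_0,z_1,\dots,z_{m+1}),\qquad x=z_0,\quad y=z_{m+1}.$$
Its $N$ coordinates are independent, each with law
$$2^{-m-2}\,\frac{\prod_{j=0}^m(1+q\sigma_j\sigma_{j+1})}{1+q^{m+1}\sigma_0\sigma_{m+1}}\qquad\text{on }\{\pm1\}^{m+2}.$$
This is a Markov bridge whose endpoints are independent and uniform. Sites $j$ steps apart are $q_j$-correlated, where
$$q_j=\frac{q^j-q^{2m+2-j}}{1-q^{2m+2}}\in[0,q^j].$$

Choose $q$ so that $\phi(q_1)=\kappa+2m^{-2}$. As $m\to\infty$, $q$ tends to the solution $q_0$ of $\phi(q_0)=\kappa$. We have $q_0<q_*$, because $s(q_0)=\phi(t)+\varepsilon^2>s(q_*)$. Put
$$\ell=\ell(q_1)=w\beta^{-m},\qquad\Omega=\ell/\beta,\qquad\text{so that}\quad\ell^{m+1}/\Omega^m=w.$$

Call $\omega$ *good* if the following hold:

- All mutual distances are within $N/m^3$ of their means.
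- Each link $|V(z_j,z_{j+1})|$ is within a factor $\beta^{-1/(2m+4)}$ of $\ell$.
- All other couplings between its sites are at most $we^{-c_1N}$, where $c_1=(\kappa-\phi(q_0^2))/4$.

For large $m$, Lemma 3.4(i) shows that $\omega$ is likely to be good.

*Step 2: inserting a chain.* Let $u^{(0)}$ be $u$ with $u_x,u_y$ resampled from their laws conditioned on $x,y\in\mathcal S$. Let $\xi_1,\dots,\xi_m$ be independent and uniform on $[-2,-1]\cup[1,2]$, and put $\xi=(\xi_1\cdots\xi_m)^{-1}$. For good $\omega$ we define $u^{(1)}$ from $u^{(0)}$ as follows. First set
$$u_{z_1}=\frac{(-1)^m\xi_1}{v\,\Omega^{m-1}}\prod_{j=0}^mV(z_j,z_{j+1}),\qquad u_{z_j}=\Omega\xi_j\quad(2\le j\le m).$$
Let $h_\omega$ be the resulting block on $z_1,\dots,z_m$, and let $C_0$ be its coupling to $x$ and $y$. Then add to $u_x$ and $u_y$ the diagonal entries of $C_0^*h_\omega^{-1}C_0$.

Each coupling along the chain is at most $\beta^{1/2}$ times each diagonal entry of $h_\omega$. Expanding $h_\omega^{-1}$ in paths gives $\|h_\omega^{-1}C_0\|\le C\beta^{1/2}$ and
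$$-(C_0^*h_\omega^{-1}C_0)(x,y)=\xi v+O\big(w\beta^{1/2}+we^{-c_1N}\big).\tag{3.9}$$
The direct path gives $\xi v$. Longer paths along the links give the first error, and paths using any other coupling give the second.

*Step 3: the law hardly changes.* Put
$$\chi(\omega)=1[\omega\text{ good}]\,\frac{\mathbb P(x\in\mathcal S)\,\mathbb P(y\in\mathcal S)}{(pR)^2}\lesssim1.$$
Given $\omega$, let $L_\omega$ be the density of the law of $u^{(1)}$ with respect to that of $u$. It depends only on the variables on $\omega$.

For large $m$ and small $\theta$, all new values are exponentially small, so $\rho_z\approx p$ there. Any $j$ of them have a joint Lebesgue density $\lesssim w^{-j}$. Hence $\mathbb EL_\omega L_{\omega'}=1$ for disjoint good chains, and $\mathbb EL_\omega L_{\omega'}\lesssim(pw)^{-j}$ if they share $j$ sites.

The bridge has density at most $(1-q^{m+1})^{-N}$ with respect to the free Markov chain. The transition kernels of that chain are radial, so each entry is at most the reciprocal size of its sphere. For fixed good $\omega$, an independent $\omega'$ therefore shares $j$ sites with it with probability at most
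$$C_m(1-q^{m+1})^{-N}\,2^{-N}\exp\big(-(j-1)N(s(q_1)-Cm^{-3})\big).$$
Now $2^Npw\approx e^{\kappa N}$ and $pwe^{Ns(q_1)}\approx e^{-2N/m^2}$. Since $j\le m+2$,
$$\operatorname{Var}\big(\mathbb E_\omega[\chi L_\omega]\big)\lesssim e^{N(-\kappa+C/m)}.$$
We fix $m$ so that this is at most $e^{-\kappa N/2}$. The same estimate holds for $u^{(0)}$. As $F$ is bounded,
$$\mathbb E\,\chi\,\big[F(h_a(u^{(1)}))-F(h_a(u^{(0)}))\big]=O(e^{-\kappa N/4}).\tag{3.10}$$

*Step 4: the chain acts as one matrix element.* Put $A=h(u^{(0)})+\xi v\mathsf e_{xy}$ and $\Theta=\beta^{-1/20}$. The chain is independent of the original $h$, and each of its sites is uniform. By Proposition 2.1(b) and spectral averaging, the following are likely, at a rate independent of $\theta$ and $\sigma$:
$$\omega\cap\mathcal L=\emptyset,\qquad\|V_z\|_h^2\le\Theta w\ \ (z\in\omega),\qquad\|\delta_x\|_A^2,\ \|\delta_y\|_A^2\le\Theta/w.$$
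For $b$ supported on $\mathcal L$, the block inversion formula reads
$$\langle b,(A-i\nu)^{-1}b\rangle=\langle b,\mathcal Gb\rangle+\sum_{x',y'\in\{x,y\}}\langle b,\mathcal GV_{x'}\rangle\,(A-i\nu)^{-1}(x',y')\,\langle V_{y'},\mathcal Gb\rangle.$$
With (2.3), it gives $\|V_{z_j}\|_A^2\lesssim\Theta^3w$.

Put $A_a=h_a(u^{(0)})+\xi v\mathsf e_{xy}$. By interlacing, $\operatorname{Tr}(1+|A-i\eta|^{-1})\le Z+CM$. So the argument for (2.5) transfers these bounds to $A_a$ at the cost of a factor $\tau^3$. The rows $\eta\sqrt aW_{z_j}$ have squared $A_a$-norm at most $\tau^C\eta\le w$, overwhelmingly.

In $h_a(u^{(1)})-\mu$, with $|\mu|\le C\eta$, we eliminate the sites $z_1,\dots,z_m$. Their coupling to the other sites is $C_0+C_1$, where the rows of $C_1$ have squared $A_a$-norm $\lesssim\tau^3\Theta^3w$. Their own block differs from $h_\omega$ by at most $\tau^C\eta$. The shifts of $u_x,u_y$ cancel the diagonal of $C_0^*h_\omega^{-1}C_0$, and (3.9) gives its off-diagonal entry.

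The Schur complement is therefore $A_a-\mu$ plus an error. Conjugated by $|A_a-i\eta|^{-1/2}$, this error has norm
$$\lesssim\tau^C\Big[\big(\beta^{1/2}+e^{-c_1N}+\beta\eta/w\big)\Theta+\beta^{1/2}\Theta^2+\beta^{1/2}\Theta^3\Big].$$
The three terms come from $C_0^*h_\omega^{-1}C_0$, from the cross terms, and from $C_1^*h_\omega^{-1}C_1$. For large $m$ and small $\sigma$, the bound is at most $\beta^{1/4}$. Lemma A.2 yields
$$\mathbb E\,\chi\,\big|F(h_a(u^{(1)}))-F(A_a)\big|\le e^{-cN},$$
with $c$ independent of $\theta$ and $\sigma$.

Combine this with (3.10), and remove the restriction to good chains at a cost $e^{-cN}$. Since $x,y$ are independent and uniform, multiplication by $(2^NpR)^2\approx(MR)^2$ gives the proposition. ∎

## A Supplementary results

**Lemma A.1.** *Let $A,B$ be Hermitian and $1\le L\le1/\eta$. If $\||A-iL\eta|^{-1/2}B|A-iL\eta|^{-1/2}\|\le1/2$, then $\|b\|_{A+B}^2\lesssim L\|b\|_A^2$ for all $b$.*

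*Proof.* For $\nu\ge L\eta$, a Neumann series gives $|\langle b,(A+B-i\nu)^{-1}b\rangle|\le2\|b\|_A^2$. For $\eta\le\nu\le L\eta$, the imaginary part is at most $L$ times its value at $L\eta$. Now use (2.3). ∎

**Lemma A.2.** *Let $f\in C_c^\infty(-L,L)$, and let $A$, $A'$ and $S(\mu)$ be Hermitian. For $|\mu|\le L\eta$, suppose that the number of negative eigenvalues of $S(\mu)$ differs by a constant from the number of eigenvalues of $A'$ below $\mu$. Suppose also that*
$$\big\||A-i\eta|^{-1/2}(S(\mu)-A+\mu)|A-i\eta|^{-1/2}\big\|\le\epsilon\le1/2.$$
*Then $|\operatorname{Tr}f(MA')-\operatorname{Tr}f(MA)|\le C_f\,\epsilon\,\eta\operatorname{Tr}|A-i\eta|^{-1}$.*

The counting hypothesis holds for a Schur complement of $A'-\mu$ whenever the eliminated block stays invertible.

*Proof.* The matrix $S(\mu)$ lies between $A-\mu\pm\epsilon|A-i\eta|$. Its number of negative eigenvalues thus lies between the numbers of eigenvalues of $A$ below $\mu\mp C\epsilon\eta$. Integrate against $f'$. ∎

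**Lemma A.3.** *Write $P_k(x,y)=\mathsf k_r\big(K2^{-N}/\binom Nr\big)^{1/2}$ for $d(x,y)=r$.*

*(i) $\mathsf k_r^2+\mathsf k_{r+1}^2\ge c/N$, uniformly for $1-2r/N$ in compact subsets of $(-\sqrt{1-t^2},\sqrt{1-t^2})$.*

*(ii) For complex $\zeta=\varepsilon N+O(1)$ there is a polynomial $\mathsf p$ of degree at most $r_*$ with $\mathsf p(\zeta)=1$ and*
$$|\mathsf p(\lambda)|^2\lesssim K2^{-N}e^{N\phi(\lambda/\Gamma N)}\quad\text{for real }|\lambda|\le\Gamma N+o(N).$$

*Proof.* (i) We have $\sum_r\mathsf k_r^2=1$ and
$$b_r\mathsf k_{r+1}+b_{r-1}\mathsf k_{r-1}=(N-2k)\mathsf k_r,\qquad b_r=\sqrt{(r+1)(N-r)}.$$
These coefficients describe an eigenstate of one component of a spin $N/2$ in the eigenbasis of another. Hence $\sum_r(N-2r)^2\mathsf k_r^2=\frac12\big(N(N+2)-(N-2k)^2\big)$. A fixed fraction of the mass therefore lies in $|1-2r/N|\le0.9\sqrt{1-t^2}$.

On the stated compact sets, the form $\mathsf k_r^2+\mathsf k_{r+1}^2-(N-2k)\mathsf k_r\mathsf k_{r+1}/b_r$ is uniformly positive definite. By the recursion it changes by a factor $1+O(1/N)$ per step. This proves (i).

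(ii) Choose $r\in\{r_*-1,r_*\}$ with $\mathsf k_r^2\ge c/N$. Let $\mathcal K_r(x)$ be the Krawtchouk polynomial, the coefficient of $z^r$ in $(1-z)^x(1+z)^{N-x}$. Then $\mathcal K_r(k)^2=\mathsf k_r^22^N\binom Nr/K$.

On the circle $|z|^2=r/(N-r)$, the sum $|1-z|^2+|1+z|^2$ is constant. Cauchy's estimate and the weighted arithmetic–geometric mean inequality give
$$|\mathcal K_r(x)|^2\lesssim\binom Nre^{N\phi(1-2\operatorname{Re}x/N)}$$
for $x$ within $o(N)$ of $[0,N]$. Take $\mathsf p(\lambda)=\mathcal K_r(k+(\zeta-\lambda)/2\Gamma)/\mathcal K_r(k)$. ∎

The last lemma is a crude form of the Rudelson–Vershynin inequality [RV08], proved by Maurey's empirical method.

**Lemma A.4.** *Let $A$ be a matrix on $\mathcal Q_N$ with entries bounded by one. Let $S$ contain the sites independently, with probabilities at most $q$. It is likely that, for all real $\psi$,*
$$\sum_{x\in S}|(A\psi)(x)|^2\le CN^3\big(q\|A\|^2\|\psi\|_2^2+\|\psi\|_1^2\big).$$

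*Proof.* Normalize $\|\psi\|_1=1$ and fix a dyadic $\lambda\in[2^{-N},1]$. By Hoeffding's inequality, some average $\psi'$ of $j=\lceil CN/\lambda^2\rceil$ signed point masses satisfies $\|A(\psi-\psi')\|_\infty\le\lambda/4$. The set $B=\{|A\psi'|\ge\lambda/2\}$ contains $\{|A\psi|\ge\lambda\}$, and $|B|\le16\|A\|^2\|\psi\|_2^2/\lambda^2$.

There are at most $2^{(N+1)j}$ such sets $B$. By Chernoff's bound, it is likely that all of them satisfy $|S\cap B|\le2q|B|+3Nj$. Multiply by $\lambda^2$ and sum over $\lambda$. Entries below $2^{-N}$ contribute at most one. ∎
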